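\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\bibpunct{(}{)}{;}{a}{}{,}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sym}{\mathbb{S}^n}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The Optimal Smoothed Rank of the Burer--Monteiro Method\\ by Estimator Augmentation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
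The Burer--Monteiro method solves a semidefinite program by optimizing over an $n\times p$ factor of its variable. For the Max-Cut relaxation, a width $p$ of order $\sqrt n$ excludes spurious second-order critical points for almost every cost matrix, and no smaller order does. We determine the width that is needed after an arbitrary cost matrix is perturbed by Gaussian noise of relative size $\sigma$. For programs whose $d\times d$ diagonal blocks are fixed to the identity, with $d=1$ giving Max-Cut, the expected rank of the solution and the expected width beyond which all second-order critical points are optimal are both $O(n^{2/5}(d/\sigma)^{3/5})$. For fixed $\sigma$ and $d\le\sqrt n$, this order is optimal in both $n$ and $d$. The proof augments the solution with its dual slack matrix. After a small regularization, the noise is an explicit bijective function of this pair, and the Jacobian of the bijection forces the small eigenvalues of the slack to repel. The dependence of the Lagrange multipliers on the noise is handled by a Gaussian comparison, without a union bound over the multipliers.
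\end{abstract}

\section{Introduction}

Consider the semidefinite program (SDP)
\begin{equation}\label{eq:sdp}
\val(C)=\max\{\ip{C}{X}: X\succeq0,\ \calD X=I\},
\end{equation}
where $C$ is a symmetric $n\times n$ cost matrix, $d$ divides $n$, and $\calD$ keeps the $d\times d$ diagonal blocks of a matrix and sets the other entries to zero. For $d=1$ this is the Max-Cut relaxation \citep{GW95}. For $d>1$ it is the Orthogonal-Cut relaxation \citep{BKS16}, which is used to synchronize rotations. Large instances are commonly solved by the method of \citet{BM03}, which applies local optimization to
\begin{equation}\label{eq:bm}
\max\{\ip{C}{YY^\T}: Y\in\R^{n\times p},\ \calD(YY^\T)=I\}.
\end{equation}
Memory grows in proportion to the width $p$. Since \eqref{eq:bm} is not convex, one wants the smallest width at which all of its second-order critical points solve \eqref{eq:sdp}.

The general answer is the Barvinok--Pataki bound, which here is about $\sqrt{n(d+1)}$. A solution of at most this rank always exists \citep{Barvinok95,Pataki98}. Above the bound there is no spurious second-order critical point for almost every $C$ \citep{BVB20}, although exceptional costs exist \citep{OSV22}. Slightly below it, spurious points occur on a set of costs of positive measure \citep{WW20}. The smoothed analyses of \citet{BBJN18}, \citet{PJB18} and \citet{CM22} all require a width of at least this order. Smaller widths are known to give approximate optimality \citep{MMMO17}. They give exact optimality under structural assumptions, such as a well-conditioned planted solution \citep{BBV16,MB24,Ling25,REW24} or a cost of small rank-width \citep{Wu26}. In practice the method succeeds well below the bound, and \citet{REW24} suggest as an explanation that the bad costs form a small set which typical costs avoid. For a purely Gaussian cost and $d=1$, \citet{Hastings00} predicted that the solution has rank of order $n^{2/5}$, and \citet{AM04} supported this numerically. The rank of Max-Cut solutions is also studied in two recent preprints \citep{BN26,Pre26}, the second of which treats dense random graphs and discusses this prediction. To our knowledge, no width of smaller order than the Barvinok--Pataki bound has been established for random perturbations of an arbitrary cost.

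We study the smoothed model
\begin{equation}\label{eq:model}
C=C_0+\sigma W,\qquad \|C_0\|\le1,\quad 0<\sigma\le1,
\end{equation}
where $C_0$ is any deterministic symmetric matrix and $W$ belongs to the Gaussian orthogonal ensemble (GOE), scaled so that $\|W\|\approx2$. We show that the width needed is at most of order
\begin{equation}\label{eq:p0}
p_0=n^{2/5}(d/\sigma)^{3/5},
\end{equation}
with no logarithmic factor, and that the powers of $n$ and $d$ cannot be lowered. Thus the bad costs are rare near every cost matrix, and the Gaussian exponent $2/5$ is the worst case under smoothing.

Our starting point is the estimator augmentation of \citet{Zhou14}. There the Lasso is studied together with its subgradient, because the Karush--Kuhn--Tucker (KKT) condition is a bijection between this pair and the noise, and the bijection has an explicit Jacobian. We apply the same idea to the solution of \eqref{eq:sdp}, for which the subgradient is the dual slack matrix. The landscape of \eqref{eq:bm} turns out to be governed by the small eigenvalues of this matrix.

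Section~\ref{sec:aug} constructs the bijection and derives the distribution of the augmented estimator. Section~\ref{sec:spec} uses it to bound the small eigenvalues of the slack. The upper and lower bounds on the width are given in Section~\ref{sec:rank} and discussed in Section~\ref{sec:disc}. The longer proofs are collected in Section~\ref{sec:proofs}.

We use the following notation. The space $\Sym$ of symmetric matrices carries the inner product $\ip{A}{B}=\tr(A^\T B)$. The Frobenius, operator and Euclidean norms are $\|\cdot\|_F$, $\|\cdot\|$ and $|\cdot|$. The GOE is normalized by $\E\ip{W}{A}^2=2\|A\|_F^2/n$ for $A\in\Sym$, and $\phi$ is its density. For a vector or an $n\times p$ matrix $x$, the $i$th block of $d$ rows is $x_{[i]}$. The $i$th diagonal block of a square matrix $M$ is $M_{[ii]}$. Positive and negative parts of numbers and of symmetric matrices are written $Z_+$ and $Z_-$, so that $Z=Z_+-Z_-$. The symbols $c_1,c_2,\ldots$ denote positive absolute constants, $a\lesssim b$ means that $a$ is at most an absolute constant times $b$, and ``$n$ large'' means that $n$ exceeds an absolute constant.

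\section{Estimator augmentation}\label{sec:aug}

\subsection{The basic idea}

Scaling $C$ changes neither the solutions of \eqref{eq:sdp} nor the critical points of \eqref{eq:bm}. From now on we divide \eqref{eq:model} by $\sigma$ and write
\begin{equation}\label{eq:scaled}
C=C_0+W,\qquad \|C_0\|\le K-3,\qquad K=3+1/\sigma .
\end{equation}
Then $\|C\|\le K$ whenever $\|W\|\le3$.

Because $I$ is strictly feasible, there is a block-diagonal $\Lambda^*\in\Sym$ such that every solution $X^*$ of \eqref{eq:sdp} satisfies
\begin{equation}\label{eq:kkt0}
S^*=\Lambda^*-C\succeq0,\qquad S^*X^*=0 .
\end{equation}
It follows that $\Lambda^*=\calD(CX^*)$ is unique and that $\tr\Lambda^*=\val(C)$. Let $s_1^*\le\cdots\le s_n^*$ be the eigenvalues of the slack $S^*$.

To obtain a Lipschitz bijection, we put $\eps=n^{-10}$ and regularize:
\begin{equation}\label{eq:reg}
U(C)=\max_{X\succeq0}\{\ip{C}{X}-R(X)\},\qquad
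R(X)=\frac\eps2\|X\|_F^2+\frac1{2\eps}\|\calD X-I\|_F^2 .
\end{equation}
The maximizer $X$ is unique. It is a least-squares estimator whose nonsmooth penalty is the indicator of the semidefinite cone. With $\Lambda=(\calD X-I)/\eps$, its KKT condition is
\begin{equation}\label{eq:kkt}
C=\eps X+\Lambda-S,\qquad X\succeq0,\quad S\succeq0,\quad SX=0,
\end{equation}
where $-S$ is a subgradient of the penalty at $X$. We call $(X,S)$ the augmented estimator. The regularization has a negligible effect on the slack.

\begin{lemma}\label{lm:approx}
If $n$ is large and $\|C\|\le K\le n$, then
\[
\|\Lambda\|_F\le3n^{3/2},\qquad \tfrac12I\preceq\calD X\preceq2I,\qquad \|S-S^*\|\le1/n .
\]
\end{lemma}

The plan is to estimate the correlation between $W$ and the lowest eigenvectors of $S$ in two ways. The Jacobian of \eqref{eq:kkt} gives a lower bound, which is large when many eigenvalues of $S$ are close to zero. A Gaussian comparison gives an upper bound with the same leading term. Subtracting the two limits the number of small eigenvalues.

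\subsection{The bijection}

Since $SX=0$, the pair $(X,S)$ is equivalent to the single matrix $Z=\eps X-S$, with $X=Z_+/\eps$ and $S=Z_-$. This is the parameterization of \citet{Minty62}. Condition \eqref{eq:kkt} becomes
\begin{equation}\label{eq:H}
C=H(Z),\qquad H(Z)=Z+\eps^{-2}\calD Z_+-\eps^{-1}I .
\end{equation}

\begin{lemma}\label{lm:bij}
The map $H$ is a bijection of $\Sym$, and both $H$ and $H^{-1}$ are Lipschitz.
\end{lemma}
\begin{proof}
For each $C$, the solutions of $H(Z)=C$ correspond to the solutions of \eqref{eq:kkt}, of which there is exactly one. The map $Z\mapsto Z_+$ is Lipschitz, and hence so is $H$. Strong convexity of $R$ makes $X$ a Lipschitz function of $C$, and $Z=C-\Lambda$ with $\Lambda$ affine in $X$.
\end{proof}

Outside a null set, $Z$ has distinct nonzero eigenvalues $z_1>\cdots>z_n$, with orthonormal eigenvectors $v_1,\ldots,v_n$. The corresponding eigenvalues of $X$ and $S$ are $q_a=(z_a)_+/\eps$ and $s_a=(z_a)_-$, so $q_a$ is nonincreasing and $s_a$ is nondecreasing in $a$. The matrices $E_{aa}=v_av_a^\T$ and $E_{ab}=(v_av_b^\T+v_bv_a^\T)/\sqrt2$, $a<b$, form an orthonormal basis of $\Sym$. By first-order perturbation theory, the derivative $\Omega$ of $Z\mapsto Z_+$ is diagonal in this basis, with entries
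\begin{equation}\label{eq:omega}
\omega_{ab}=\frac{\eps(q_a-q_b)}{z_a-z_b}\quad(a<b),\qquad \omega_{aa}=\mathbf 1(z_a>0).
\end{equation}
Thus the Jacobian is $H'(Z)=\mathrm{Id}+\eps^{-2}\calD\Omega$. We will need the diagonal of its inverse,
\[
t_{ab}=\ip{E_{ab}}{H'(Z)^{-1}E_{ab}}\quad(a\le b),\qquad r_{ab}=\frac{t_{ab}}{z_a-z_b}\quad(a<b).
\]
On the range of $\Omega$, define the inner product
\[
B(\Delta,\Delta')=\ip{\Delta}{\Omega^{+}\Delta'}+\eps^{-2}\ip{\calD\Delta}{\calD\Delta'},
\]
where $\Omega^+$ is the pseudoinverse.

\begin{lemma}\label{lm:var}
All $t_{ab}$ are nonnegative, and $t_{ab}=1$ if $\omega_{ab}=0$. For every $\Delta$ in the range of $\Omega$,
\[
\ip{E_{ab}}{\Delta}^2\le\omega_{ab}t_{ab}\,B(\Delta,\Delta).
\]
\end{lemma}
\begin{proof}
Let $\dot Z=H'(Z)^{-1}E_{ab}$ and $\Delta_0=\Omega\dot Z$. Pairing $E_{ab}=\dot Z+\eps^{-2}\calD\Delta_0$ with $\Delta$ gives $\ip{E_{ab}}{\Delta}=B(\Delta_0,\Delta)$. In particular, $B(\Delta_0,\Delta_0)=\omega_{ab}t_{ab}$. The inequality is now the Cauchy--Schwarz inequality, and $t_{ab}\ge0$ if $\omega_{ab}>0$. If $\omega_{ab}=0$, then $H'(Z)E_{ab}=E_{ab}$.
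\end{proof}

\subsection{The sampling distribution}

\begin{theorem}\label{thm:density}
Under \eqref{eq:scaled}, the augmented estimator $Z$ has the density
\begin{equation}\label{eq:density}
\pi(Z)=\phi\big(H(Z)-C_0\big)\,\big|\det H'(Z)\big| .
\end{equation}
For every bounded Lipschitz map $F:\Sym\to\Sym$,
\begin{equation}\label{eq:stein}
\frac n2\,\E\ip{W}{F(Z)}=\E\tr\big[F'(Z)H'(Z)^{-1}\big].
\end{equation}
\end{theorem}
\begin{proof}
Formula \eqref{eq:density} is the change of variables for the bi-Lipschitz map $H$. For \eqref{eq:stein}, apply Gaussian integration by parts \citep{Stein81} to the Lipschitz map $F\circ H^{-1}$. The chain rule holds almost everywhere because $H$ and $H^{-1}$ preserve null sets.
\end{proof}

We use \eqref{eq:stein} with a field that selects eigenvectors by their order.

\begin{corollary}\label{cor:field}
Let $1\le j<n$ and $\tau>0$. Put $f_a=(1-s_a/\tau^2)_+$ for $a\le j$ and $F=\sum_{a\le j}f_av_av_a^\T$. Then
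\begin{equation}\label{eq:field}
\frac n2\,\E\ip{W}{F}\ \ge\ \E\sum_{a\le j<b}f_ar_{ab}.
\end{equation}
\end{corollary}
\begin{proof}
Set $f_a=0$ for $a>j$. Almost everywhere, $F'(Z)$ is diagonal in the basis $(E_{ab})$, with nonnegative entries $(f_a-f_b)/(z_a-z_b)$ and $\partial f_a/\partial z_a$. By Lemma~\ref{lm:var}, the trace in \eqref{eq:stein} is at least the sum in \eqref{eq:field}.

The field $F$ is discontinuous where $\delta=z_j-z_{j+1}$ vanishes. We therefore apply \eqref{eq:stein} to the Lipschitz field $\min\{1,(\delta/\eta-1)_+\}F$. For fixed $n$, differentiating the cutoff contributes $O(\eta^{-1})P(\delta\le2\eta)$. By \eqref{eq:density} and Lemma~\ref{lm:bij}, $\pi$ is bounded by a multiple of a Gaussian density. Weyl's integration formula, whose Jacobian contains the factor $\delta$, then gives $P(\delta\le2\eta)=O(\eta^2)$. Let $\eta\to0$, using dominated convergence on the left and monotone convergence on the right.
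\end{proof}

\begin{remark}
The order of the $z_a$ ranks the vectors in the kernel of $S$ by their weight in $X$, and the other vectors by their eigenvalue in $S$. So $F$ is a function of the augmented estimator, but not of $X$ or $S$ alone.
\end{remark}

\section{The spectrum of the slack}\label{sec:spec}

\subsection{Relevant existing results}

Two Gaussian inequalities are used. The first is concentration: if $h$ is $L$-Lipschitz in the Frobenius norm, then
\begin{equation}\label{eq:conc}
P\{h(W)\ge\E h(W)+x\}\le e^{-nx^2/(4L^2)},\qquad x\ge0 .
\end{equation}
The second is the Sudakov--Fernique inequality, in the form given by \citet{Chatterjee05}. If two Gaussian vectors $(\xi_l)$ and $(\zeta_l)$ have the same means and $\E(\xi_k-\xi_l)^2\le\E(\zeta_k-\zeta_l)^2$ for all $k,l$, then $\E\max_l\xi_l\le\E\max_l\zeta_l$. It extends to separable processes by monotone convergence. The condition on increments holds when the variances agree and the covariances of $\xi$ are at least those of $\zeta$. The next lemma records a standard application \citep[see, e.g.,][]{DS01}.

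\begin{lemma}\label{lm:sf}
Let $\mathcal M\subset\R^{n\times p}$ be compact, let $h$ be continuous on $\mathcal M$, and let $G$ be an $n\times p$ standard Gaussian matrix. Then
\begin{equation}\label{eq:sf}
\E\max_{M\in\mathcal M}\big\{\ip{W}{(MM^\T)^{1/2}}+h(M)\big\}\le\E\max_{M\in\mathcal M}\big\{2n^{-1/2}\ip GM+h(M)\big\}.
\end{equation}
Consequently, for $A\succ0$ and $\alpha>0$,
\begin{equation}\label{eq:edge}
\E\lambda_{\max}(\sqrt\alpha\,W-A)\le\alpha n^{-1}\tr A^{-1},
\end{equation}
and $P(\|W\|>3)\le2e^{-n/4}$.
\end{lemma}
\begin{proof}
The increments are ordered by the inequality $\|(MM^\T)^{1/2}-(NN^\T)^{1/2}\|_F^2\le2\|M-N\|_F^2$ of \citet{AY81}. For \eqref{eq:edge}, take $\mathcal M$ to be the unit sphere and use $2\sqrt{\alpha/n}\,g^\T v-v^\T Av\le(\alpha/n)g^\T A^{-1}g$. The case $A=I$, $\alpha=1$ gives $\E\lambda_{\max}(W)\le2$, and \eqref{eq:conc} completes the proof.
\end{proof}

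\subsection{The Jacobian}

Without the constraints, $r_{ab}$ would be the repulsion $1/(s_b-s_a)$ between two eigenvalues. The constraints weaken this repulsion, and the following lemma bounds the loss.

\begin{lemma}\label{lm:jac}
Let $n$ be large and $\|C\|\le K\le n$. Let $j<b$, let $f_1,\ldots,f_j\in[0,1]$, and put $T=\sum_{a\le j}f_a$. Then
\[
\sum_{a\le j}f_ar_{ab}\ \ge\ \frac{(T-12d)_+}{s_b+w},\qquad w=\frac{12dK}{T+4d}.
\]
\end{lemma}

No delocalization of the eigenvectors is assumed. Its place is taken by the identity $\sum_aq_a|v_{a[i]}|^2=\tr X_{[ii]}$, whose right-hand side is controlled by the constraints.

\subsection{The noise along an eigenvector}

For $\kappa>0$, let $m(\kappa)=n^{-1}\tr(S+\kappa I)^{-1}$.

\begin{lemma}\label{lm:noise}
Let $n\ge2$ and $n^{-1/3}\le\tau\le1$. With probability at least $1-c_1ne^{-n\tau^3/20}$, for all $\kappa>0$ and all $a$ with $q_a\le2n$,
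\begin{equation}\label{eq:noise}
\tau\,v_a^\T Wv_a\le s_a+\kappa+(2\tau+3\tau^2)\,m(\kappa)+3\tau^2 .
\end{equation}
\end{lemma}

\begin{remark}
The slack depends on $W$ through the multiplier $\Lambda$, which has $n(d+1)/2$ free entries. A union bound over $\Lambda$ is too expensive, since we will use \eqref{eq:noise} with $n\tau^3$ of order $p_0$. Instead, we reward one eigenvector of the variable $X$ inside the optimization problem itself. An eigenvector is orthogonal to the rest of $X$, while any two positive semidefinite matrices have a nonnegative inner product. These two facts give the covariance inequalities that Gaussian comparison requires.
\end{remark}

\subsection{Repulsion at the edge}

Combining Corollary~\ref{cor:field} with Lemmas~\ref{lm:jac} and~\ref{lm:noise} gives our central estimate.

\begin{theorem}\label{thm:edge}
Under \eqref{eq:scaled}, for every $1\le j\le n/2$,
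\[
\E\,\frac1{s^*_{2j}+dK/j}\ \lesssim\ \Big(\frac nj\Big)^{2/3}.
\]
\end{theorem}

\begin{remark}
The $j$th eigenvalue of a GOE matrix lies at a distance of order $(j/n)^{2/3}$ from the edge. Theorem~\ref{thm:edge} says that the slack is at least as spread out, up to a resolution $dK/j$, whatever $C_0$ is. The two scales meet when $j$ is of order $p_0$.
\end{remark}

\section{Rank and landscape}\label{sec:rank}

\subsection{A deterministic criterion}

\begin{definition}
A feasible point $Y$ of \eqref{eq:bm} is \emph{second-order critical} if there is a block-diagonal $\Lambda_Y\in\Sym$ such that $S_Y=\Lambda_Y-C$ satisfies $S_YY=0$ and
\begin{equation}\label{eq:soc}
\ip{S_Y}{\Delta\Delta^\T}\ge0\quad\text{whenever}\quad\calD(\Delta Y^\T+Y\Delta^\T)=0 .
\end{equation}
It is \emph{spurious} if in addition $YY^\T$ does not solve \eqref{eq:sdp}. Let $p^*(C)$ be the least $p\ge d$ such that there is no spurious point of any width at least $p$. Let $r^*(C)$ be the largest rank of a solution of \eqref{eq:sdp}.
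\end{definition}

These are the usual conditions \citep{BVB20,WW20}, and every local maximizer satisfies them. The next proof averages \eqref{eq:soc} over random tangent directions, a device of \citet{MMMO17}, \citet{MB24} and \citet{Ling25}. The criteria of \citet{Ling25} and \citet{REW24} involve the spectral gap above a planted solution. Ours involves a sum of eigenvalues and allows solutions of any rank.

\begin{lemma}\label{lm:crit}
If there is a spurious point of width $p\ge3$, then $p\le n+2$ and
\[
s_1^*+\cdots+s^*_{p-2}\le6d\|C\| .
\]
\end{lemma}
\begin{proof}
Let $Y$ be spurious, let $X^*$ solve \eqref{eq:sdp}, and put $\gamma=\val(C)-\ip C{YY^\T}>0$. Since $\tr\Lambda_Y=\ip C{YY^\T}$, we have $\gamma=\ip{S^*}{YY^\T}=-\ip{S_Y}{X^*}$.

Fix a unit vector $g\in\R^p$ and put $y=Yg$, so that $S_Yy=0$. Draw $x\sim\mathcal N(0,X^*)$, and let $\Theta=\calD(yx^\T)$ and $\Delta=xg^\T-\Theta Y$. The $i$th diagonal block of $\Delta Y^\T$ is the antisymmetric matrix $x_{[i]}y_{[i]}^\T-y_{[i]}x_{[i]}^\T$. Hence \eqref{eq:soc} gives
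\[
0\le x^\T S_Yx-2x^\T S_Y\Theta y+\ip{S_Y}{\Theta YY^\T\Theta^\T}.
\]
The first term has mean $-\gamma$. Because $S^*x=0$ and $\E x_{[i]}x_{[i]}^\T=I_d$,
\[
\E x^\T S_Y\Theta y=\E x^\T(\Lambda_Y-\Lambda^*)\Theta y=y^\T(\Lambda_Y-\Lambda^*)y=-y^\T S^*y .
\]
The matrix $\Theta YY^\T\Theta^\T$ is positive semidefinite, and its diagonal blocks have means $d\,y_{[i]}y_{[i]}^\T$. So the last term has mean at most $d\,y^\T\Lambda_Yy+d\|C\||y|^2$, where $y^\T\Lambda_Yy=y^\T Cy$. Therefore
\begin{equation}\label{eq:gap}
\gamma\le2y^\T S^*y+2d\|C\||y|^2 .
\end{equation}
Let $g_1,\ldots,g_p$ be orthonormal eigenvectors of $Y^\T Y$ with eigenvalues $\mu_1\le\cdots\le\mu_p$. The vectors $y_a=Yg_a$ are orthogonal, $|y_a|^2=\mu_a$, and $\sum_ay_a^\T S^*y_a=\gamma$. Summing \eqref{eq:gap} over $a=1,2,3$ gives $\gamma\le6d\|C\|\mu_3$. Thus $\mu_3>0$, which forces $p-2\le n$. Ky Fan's principle applied to $y_3,\ldots,y_p$ gives $\gamma\ge\mu_3(s_1^*+\cdots+s_{p-2}^*)$.
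\end{proof}

\subsection{The upper bound}

\begin{theorem}\label{thm:upper}
Under \eqref{eq:model}, with $p_0=n^{2/5}(d/\sigma)^{3/5}$, every integer $p\ge1$ satisfies
\[
P\big\{\max(p^*(C),r^*(C))>p\big\}\lesssim(p_0/p)^{5/3}.
\]
In particular, $\E\,p^*(C)\lesssim p_0$ and $\E\,r^*(C)\lesssim p_0$, uniformly in $C_0$.
\end{theorem}
\begin{proof}
Use the scaling \eqref{eq:scaled}, in which $K\le4/\sigma$. Since $p_0\ge d$, we may assume that $p\ge\max(5,d)$. Put $j=\lfloor(p-2)/3\rfloor$. If $3j>n$, then $p\ge n+3$ and the probability is zero by Lemma~\ref{lm:crit}.

Let $3j\le n$, and suppose that $\|C\|\le K$ and $s^*_{2j}>6dK/j$. Then $s_1^*+\cdots+s^*_{3j}>6d\|C\|$, so $p^*\le p$ by Lemma~\ref{lm:crit}. Also $r^*<2j$ by \eqref{eq:kkt0}. Theorem~\ref{thm:edge} and Markov's inequality give
\[
P(s^*_{2j}\le6dK/j)\lesssim\frac{dK}{j}\Big(\frac nj\Big)^{2/3}\lesssim(p_0/p)^{5/3}.
\]
Finally, $P(\|C\|>K)\le2e^{-n/4}\lesssim(p_0/p)^{5/3}$ because $p\lesssim n$. Summing the tail over $p$ bounds the expectations.
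\end{proof}

\begin{remark}
The ratio of $p_0$ to $\sqrt{nd}$ is $(d/n)^{1/10}\sigma^{-3/5}$. So Theorem~\ref{thm:upper} improves on the Barvinok--Pataki bound whenever $\sigma\gg(d/n)^{1/6}$. It is consistent with \citet{WW20}, since it bounds the probability of their bad set without making it zero. It also covers synchronization with Gaussian noise at any fixed signal-to-noise ratio, with no requirement that the relaxation be tight.
\end{remark}

\subsection{The lower bound}

\begin{theorem}\label{thm:lower}
Let $C_0=0$ and $d\le\sqrt n$. With probability tending to one as $n\to\infty$, uniformly in $d$, every solution of \eqref{eq:sdp} has rank at least $c_2n^{2/5}d^{3/5}$.
\end{theorem}

A global maximizer of \eqref{eq:bm} is spurious when $p$ is below the rank of every solution. The two theorems therefore determine the smoothed order of the width.

\begin{corollary}\label{cor:sharp}
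For $n$ large, $d\le\sqrt n$ and $0<\sigma\le1$,
\[
n^{2/5}d^{3/5}\ \lesssim\ \sup_{\|C_0\|\le1}\E\,p^*(C_0+\sigma W)\ \lesssim\ \sigma^{-3/5}\,n^{2/5}d^{3/5},
\]
and the same holds with $r^*$ in place of $p^*$.
\end{corollary}

\begin{remark}
The proof of Theorem~\ref{thm:lower} makes rigorous the balance described by \citet{AM04}, between the energy lost to a finite width and the energy lost to the spectral edge. We claim no priority for the centered case with $d=1$. The theorem is included to show that the bound for arbitrary $C_0$ is sharp.
\end{remark}

\section{Discussion}\label{sec:disc}

The two halves of the argument use different information. The proof of Lemma~\ref{lm:noise} needs only that $R$ is convex, apart from a bound on its curvature that is used for the smallest weights. The constraints enter through Lemma~\ref{lm:jac}, where they set the resolution $dK/j$. To bound the rank for another family of SDPs by this method, one would need a counterpart of that lemma.

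Three questions remain. First, Corollary~\ref{cor:sharp} is sharp in $n$ and $d$, but we do not know whether the factor $\sigma^{-3/5}$ is optimal. Second, the tail bound in Theorem~\ref{thm:upper} is polynomial in $p/p_0$, and we expect the true decay to be much faster. Third, our results concern exact critical points. A running-time bound at width $p_0$ would require their extension to approximate critical points, as \citet{CM22} obtained above the Barvinok--Pataki bound.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lm:approx}}

By \eqref{eq:kkt0}, $\|\Lambda^*\|_F^2=\|\Lambda^*(X^*)^{1/2}\|_F^2=\|C(X^*)^{1/2}\|_F^2\le n^3$. Hence $\|S^*\|\le2n^{3/2}$. Comparing $X$ with $X^*$ in \eqref{eq:reg} gives $\val(C)-\ip CX\le\frac\eps2(n^2-\|\Lambda\|_F^2)$. Since $\calD X=I+\eps\Lambda$,
\[
0\le\ip{S^*}{X}=\val(C)-\ip CX+\eps\ip{\Lambda^*}{\Lambda}\le\frac\eps2\big(n^2+\|\Lambda^*\|_F^2-\|\Lambda-\Lambda^*\|_F^2\big).
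\]
It follows that $\|\Lambda\|_F\le3n^{3/2}$ and $\ip{S^*}X\le\eps n^3$. The bounds on $\calD X$ are immediate, and they give $\tr X\le2n$. By \eqref{eq:kkt}, $(\Lambda-\Lambda^*)X^{1/2}=-S^*X^{1/2}-\eps X^{3/2}$. Thus
\[
\tfrac12\|\Lambda-\Lambda^*\|_F^2\le\|(\Lambda-\Lambda^*)X^{1/2}\|_F^2\le2\|S^*\|\ip{S^*}X+2\eps^2(2n)^3\lesssim n^{-11/2}.
\]
The last claim follows from $S-S^*=\Lambda-\Lambda^*+\eps X$. \qed

\subsection{Proof of Theorem~\ref{thm:edge}}

\begin{proof}[Proof of Lemma~\ref{lm:jac}]
We construct numbers $u_a,k_a\ge0$ for $a\le j$ such that
\begin{equation}\label{eq:uk}
(1-u_a)^2\le r_{ab}(s_b+k_a),\qquad\sum_au_a\le4d,\qquad\sum_ak_a\le4d(s_b+3K).
\end{equation}
These imply the lemma. Indeed, by the Cauchy--Schwarz inequality,
\[
(T-4d)_+^2\le\Big(\sum_af_ar_{ab}\Big)\sum_af_a(s_b+k_a)\le\Big(\sum_af_ar_{ab}\Big)(T+4d)(s_b+w),
\]
and $(T-4d)_+^2\ge(T-12d)_+(T+4d)$.

If $z_a<0$, then $t_{ab}=1$ and $r_{ab}\ge1/s_b$, so we take $u_a=k_a=0$. If $z_a>0$, put
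\[
\Theta=\calD(v_bv_a^\T),\qquad N=q_a^{-1}v_bv_a^\T-\Theta,\qquad
\Delta=\frac{NX+XN^\T}{\sqrt2}=E_{ab}-\frac{\Theta X+X\Theta^\T}{\sqrt2}.
\]
The compression of $\Delta$ to the kernel of $X$ is zero, so $\Delta$ lies in the range of $\Omega$. We have $\ip{E_{ab}}\Delta=1-u_a$, where
\[
u_a=\sum_i\big\{q_a|v_{a[i]}|^2|v_{b[i]}|^2+q_b(v_{a[i]}^\T v_{b[i]})^2\big\}.
\]
Lemma~\ref{lm:approx} gives
\begin{equation}\label{eq:flat}
\sum_aq_a|v_{a[i]}|^2=\tr X_{[ii]}\le2d .
\end{equation}
Since $q_b\le q_a$, this proves $\sum_au_a\le4d$.

Next we evaluate $B(\Delta,\Delta)$. If $z_k,z_l>0$, then $\omega_{kl}=1$. If $z_k>0>z_l$, then $1/\omega_{kl}=1+s_l/(\eps q_k)$ and $v_l^\T\Delta v_k=q_kv_l^\T Nv_k/\sqrt2$. Therefore
\[
\ip{\Delta}{\Omega^+\Delta}=\|\Delta\|_F^2+\eps^{-1}\tr(SNXN^\T).
\]
Moreover,
\[
\tr(SNXN^\T)=s_b/q_a-2s_bv_b^\T\Theta v_a+\tr(S\Theta X\Theta^\T),
\]
where $v_b^\T\Theta v_a=\sum_i|v_{a[i]}|^2|v_{b[i]}|^2\ge0$. Thus $\eps q_aB(\Delta,\Delta)\le s_b+k_a$ with
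\begin{equation}\label{eq:k}
k_a=q_a\big\{\tr(S\Theta X\Theta^\T)+\eps\|\Delta\|_F^2+\eps^{-1}\|\calD\Delta\|_F^2\big\}.
\end{equation}
By \eqref{eq:omega}, $\omega_{ab}t_{ab}=\eps(q_a-q_b)r_{ab}\le\eps q_ar_{ab}$. Lemma~\ref{lm:var} now gives the first inequality in \eqref{eq:uk}.

It remains to sum \eqref{eq:k}. We have $\|\Theta\|_F\le1$ and $\tr X\le2n$, so $\|\Delta\|_F\le4n$. Also $\calD\Delta=-\eps(\Theta\Lambda+\Lambda\Theta^\T)/\sqrt2$, so $\|\calD\Delta\|_F^2\le18\eps^2n^3$. Hence the last two terms of \eqref{eq:k} contribute at most one to $\sum_ak_a$. For the first term, \eqref{eq:kkt} shows that $0\preceq S\preceq\tilde\Lambda$, where $\tilde\Lambda=\Lambda+(K+1)I$ is block diagonal. Using $X_{[ii]}\preceq2I_d$,
\[
\tr(S\Theta X\Theta^\T)\le\tr(\tilde\Lambda\Theta X\Theta^\T)\le2\sum_i|v_{a[i]}|^2\;v_{b[i]}^\T\tilde\Lambda_{[ii]}v_{b[i]} .
\]
By \eqref{eq:flat} and \eqref{eq:kkt}, the first term contributes at most $4d\,v_b^\T\tilde\Lambda v_b\le4d(s_b+2K+1)$. Since $K\ge4$, this completes \eqref{eq:uk}.
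\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:noise}]
Put $\alpha=2\tau+3\tau^2\le5\tau$. Fix a level $\ell>0$ and let $\beta=\tau\ell$. Define
\[
V(C)=\inf_{A\succeq0,\ \kappa>0}\big\{U(C+A)+\ell\kappa+\ell\alpha n^{-1}\tr(A+\kappa I)^{-1}\big\}+\ell\tau^2 .
\]
The function $U$ is convex, nondecreasing in the semidefinite order, and of at most quadratic growth. The same holds for $V$, since the expression in braces is jointly convex in $(C,A,\kappa)$ and $V-U$ is bounded. The subgradients of $V$ are therefore positive semidefinite, and
\begin{equation}\label{eq:affine}
V(C)=\sup_l\{\ip C{M_l}+h_l\}
\end{equation}
for a countable family of deterministic matrices $M_l\succeq0$ and numbers $h_l$.

\emph{Step 1: comparison.} Let $\mathcal K$ be the set of triples $(M,v,q)$ with $M\succeq0$, $|v|=1$, $Mv=qv$ and $\ell\le q\le(1+\tau)\ell$. Let $W'$ be an independent copy of $W$, and put
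\begin{align*}
L_1&=\sup_{\mathcal K}\big\{\ip CM-R(M)+\beta\,v^\T Wv\big\},\\
L_0&=\sup_{\mathcal K}\big\{\ip CM-R(M)+\sqrt{2\beta q+\beta^2}\;v^\T W'v\big\}.
\end{align*}
Adjoin the variables in \eqref{eq:affine} to both processes. The two enlarged processes have the same means. They have the same variances because $\|M+\beta vv^\T\|_F^2=\|M\|_F^2+2\beta q+\beta^2$.

For two triples $(M,v,q)$ and $(M',v',q')$ with $\rho=v^\T v'$, the covariance in the process for $L_1$ minus that in the process for $L_0$ equals $2/n$ times
\[
\beta\,v'^\T Mv'+\beta\,v^\T M'v+\beta^2\rho^2-\sqrt{(2\beta q+\beta^2)(2\beta q'+\beta^2)}\;\rho^2 .
\]
This is nonnegative, since $M\succeq qvv^\T$, $M'\succeq q'v'v'^\T$, and the square root is at most $\beta q+\beta q'+\beta^2$. For a triple and an index $l$, the difference is $(2/n)\beta\,v^\T M_lv\ge0$. For two indices in \eqref{eq:affine}, it is zero. The Sudakov--Fernique inequality gives $\E\max(L_1,V)\le\E\max(L_0,V)$, that is,
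\begin{equation}\label{eq:compare}
\E\,(L_1-V(C))_+\le\E\,(L_0-V(C))_+ .
\end{equation}

\emph{Step 2: the independent noise.} Condition on $W$, and fix $A\succeq0$ and $\kappa>0$. On $\mathcal K$ we have
\[
\ip CM-R(M)\le U(C+A)-\ip AM\le U(C+A)-\ell\,v^\T Av
\]
and $2\beta q+\beta^2\le\ell^2\alpha$. Hence
\[
L_0\le U(C+A)+\ell\,\big\{\lambda_{\max}(\sqrt\alpha\,W'-A)\big\}_+ .
\]
By \eqref{eq:edge}, this largest eigenvalue has mean at most the positive number $\kappa+\alpha n^{-1}\tr(A+\kappa I)^{-1}$. It is a $\sqrt\alpha$-Lipschitz function of $W'$. Applying \eqref{eq:conc} and letting $(A,\kappa)$ approach the infimum, we obtain
\[
\E\big\{(L_0-V(C))_+\mid W\big\}\le\ell\int_{\tau^2}^\infty e^{-nx^2/(4\alpha)}\,dx\le\frac{10\,\ell}{n\tau}\,e^{-n\tau^3/20}\le10\,\ell\tau^2e^{-n\tau^3/20}.
\]
By \eqref{eq:compare} and Markov's inequality, $L_1\le V(C)+\ell\tau^2$ with probability at least $1-10e^{-n\tau^3/20}$.

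By \eqref{eq:kkt}, $\nabla R(X)=C+S$ and $\ip SX=0$, so $U(C+S)=U(C)$. Taking $A=S$ in the definition of $V$, we conclude that on this event
\begin{equation}\label{eq:L1}
L_1\le U(C)+\ell\{\kappa+\alpha m(\kappa)+2\tau^2\}\quad\text{for all }\kappa>0 .
\end{equation}

\emph{Step 3: all eigenvectors.} Let $\ell_0=\eps\tau^2$, and apply \eqref{eq:L1} at every level $\ell=\ell_0(1+\tau)^k\le2n$, $k=0,1,\ldots$. There are $O(\tau^{-1}\log n)=O(n)$ such levels, which gives the stated probability.

If $\ell_0\le q_a\le2n$, then $(X,v_a,q_a)\in\mathcal K$ at one of these levels. At that level $L_1\ge U(C)+\tau\ell\,v_a^\T Wv_a$, and \eqref{eq:noise} follows.

If $q_a<\ell_0$, put $M=X+(\ell_0-q_a)v_av_a^\T$, so that $(M,v_a,\ell_0)\in\mathcal K$ at level $\ell_0$. The function $R$ is quadratic, with Hessian at most $2/\eps$, and $C-\nabla R(X)=-S$. Hence
\[
\ip CM-R(M)\ge U(C)-\ell_0s_a-\ell_0^2/\eps=U(C)-\ell_0(s_a+\tau^2),
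\]
and \eqref{eq:noise} follows from \eqref{eq:L1} again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
Put $\tau=(j/n)^{1/3}$, so that $nj\tau=j^2/\tau^2$. The expectation in the theorem is at most $j/(dK)$. We may therefore assume that $n$ is large and that
\begin{equation}\label{eq:range}
dK/j\le\tau^2/100 .
\end{equation}
This implies $j\ge n^{2/5}$, $j\ge100d$ and $K\le n$. Let $\calE$ be the intersection of $\{\|W\|\le3\}$ with the event of Lemma~\ref{lm:noise}. Its complement has probability $O(ne^{-n^{2/5}/20})$. On $\calE$, Lemmas~\ref{lm:approx} and~\ref{lm:jac} apply, and $q_a\le2n$ for all $a$.

Take $f_a$ and $F$ from Corollary~\ref{cor:field}, and let $D\ge0$ be the sum on the right of \eqref{eq:field}. Take $T\le j$ and $w$ from Lemma~\ref{lm:jac}, and define
\[
\kappa=w+\tau^2,\qquad\bar m=\min\{m(\kappa),3/2\},\qquad Q=\frac1{s_{2j}+24dK/j}.
\]

We first bound $D$ from below on $\calE$. For every $b$, the difference $(s_b+w)^{-1}-(s_b+\kappa)^{-1}$ is nonnegative. For $j<b\le2j$, it is at least $(s_{2j}+w)^{-1}-\tau^{-2}$. Thus Lemma~\ref{lm:jac} gives
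\[
D\ge(T-12d)_+\sum_{b>j}\frac1{s_b+w}\ge(T-12d)_+\Big\{n\bar m-\frac j{\tau^2}+j\Big(\frac1{s_{2j}+w}-\frac1{\tau^2}\Big)_+\Big\}.
\]
If $Q\ge2/\tau^2$, then $s_{2j}\le\tau^2/2$. In that case $T\ge j/2$, $w\le24dK/j$ and $T-12d\ge j/4$, so the last term contributes at least $j^2Q/8$. In all cases,
\begin{equation}\label{eq:lowerD}
D\ge nT\bar m-18nd-\frac{j^2}{\tau^2}+\frac{j^2}8\Big(Q-\frac2{\tau^2}\Big).
\end{equation}

Next we bound $\ip WF$ from above on $\calE$. If $f_a>0$, then $s_a<\tau^2$. When $m(\kappa)\le3/2$, inequality \eqref{eq:noise} gives
\[
v_a^\T Wv_a\le2\bar m+10\tau+w/\tau .
\]
When $m(\kappa)>3/2$, the same bound holds because $\|W\|\le3=2\bar m$. Since $Tw\le12dK$,
\begin{equation}\label{eq:upperW}
\frac n2\ip WF\le nT\bar m+5nj\tau+6ndK/\tau .
\end{equation}

The term $nT\bar m$ cancels between \eqref{eq:lowerD} and \eqref{eq:upperW}. By \eqref{eq:range}, both $nd$ and $ndK/\tau$ are at most $nj\tau=j^2/\tau^2$. Therefore
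\[
D-\frac n2\ip WF\ \ge\ \frac{j^2}8\,Q-\frac{31j^2}{\tau^2}\qquad\text{on }\calE .
\]
Off $\calE$, the left side is at least $-n^2\|W\|$, and $Q\le n$. These contribute $o(1)$ to the expectations, by the Cauchy--Schwarz inequality. The left side has nonpositive mean by Corollary~\ref{cor:field}, so $\E Q\lesssim\tau^{-2}$.

Finally, on $\calE$ we have $s_{2j}\le s^*_{2j}+1/n\le s^*_{2j}+dK/j$ by Lemma~\ref{lm:approx}. Hence $(s^*_{2j}+dK/j)^{-1}\le25Q$ on $\calE$. Off $\calE$ this quantity is at most $n$, which completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Here $C=W$. Put $\nu=n^{3/5}d^{2/5}$, and let $\val_p(W)$ be the optimal value of \eqref{eq:bm}. Both $\val$ and $\val_p$ are $n$-Lipschitz in the Frobenius norm. By \eqref{eq:conc}, their fluctuations are of order $\sqrt n=o(\nu)$.

\emph{The value of the SDP.} Let $k=\lceil n^{2/5}d^{3/5}\rceil$, so that $d\le k\le n/2$ for large $n$. Let $\lambda_1\ge\cdots\ge\lambda_n$ be the eigenvalues of $W$. We use the rigidity theorem of \citet{EYY12}: for each fixed $\eta>0$, with probability tending to one, every $\lambda_a$ with $a\le n/2$ lies within $n^{-2/3+\eta}a^{-1/3}$ of the corresponding quantile of the semicircle law. That quantile is $2-O((a/n)^{2/3})$. Hence $|\lambda_1-2|+|\lambda_k-2|\lesssim\nu/n$ with probability tending to one.

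Let the columns of $\Xi\in\R^{n\times k}$ be the top $k$ unit eigenvectors of $W$, multiplied by $\sqrt{n/k}$. Then $\Pi=(k/n)\Xi\Xi^\T$ is a uniformly distributed projector of rank $k$. Its entries satisfy $\E\Pi_{11}=k/n$, $\mathrm{Var}(\Pi_{11})\le2k/n^2$ and $\E\Pi_{12}^2\le k/n^2$. The matrix $Y$ with blocks $Y_{[i]}=(\Xi_{[i]}\Xi_{[i]}^\T)^{-1/2}\Xi_{[i]}$ is feasible, and
\[
\E\|Y-\Xi\|_F^2\le\sum_i\E\|\Xi_{[i]}\Xi_{[i]}^\T-I_d\|_F^2\le n(d+1)/k\le2\nu .
\]
When $\|W\|\le3$, we have $0\preceq\lambda_1I-W\preceq6I$, and so
\[
\ip{\lambda_1I-W}{YY^\T}\le2n(\lambda_1-\lambda_k)+12\|Y-\Xi\|_F^2 .
\]
By Markov's inequality, $\val(W)\ge2n-O(\nu)$ with probability at least $1/2$. By concentration,
\begin{equation}\label{eq:vallow}
\val(W)\ge2n-c_3\nu\quad\text{with probability tending to one.}
\end{equation}

\emph{The value at width $p$.} Let $d\le p\le n$. After a rotation of its columns, a feasible $Y$ satisfies $Y^\T Y=n\diag(\rho)$ for a probability vector $\rho$. Then $M=Y(Y^\T Y)^{1/2}$ has $(MM^\T)^{1/2}=YY^\T$, and we apply \eqref{eq:sf} to the set of these matrices $M$.

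Let $g_{ia}\in\R^d$ be the $a$th column of $G_{[i]}$. Put $A_i=G_{[i]}G_{[i]}^\T/p$ and $B_i=2(I_d+A_i)^{-1}$. Since $Y_{[i]}Y_{[i]}^\T=I_d$, the arithmetic--geometric mean inequality gives
\[
\frac2{\sqrt n}\ip GM=2\sum_i\ip{G_{[i]}\diag(\rho)^{1/2}}{Y_{[i]}}\le\sum_i\tr B_i^{-1}+\max_{a\le p}\sum_ig_{ia}^\T B_ig_{ia}.
\]
For fixed $a$, the $n/d$ terms in the last sum are independent, lie between $0$ and $2|g_{ia}|^2$, and have mean $\E\tr(B_1A_1)$ by symmetry. Their subexponential norms are $O(d)$. By Bernstein's inequality and a union bound over $a$, the mean of the maximum exceeds $(n/d)\E\tr(B_1A_1)$ by $O(\sqrt{nd\log n})$, which is $o(\nu)$ for $d\le\sqrt n$.

Write $J=A_1-I_d$. A scalar identity for each eigenvalue of $A_1$ gives
\[
\E\tr(B_1^{-1}+B_1A_1)=2d-\tfrac12\E\tr\{J^2(2I_d+J)^{-1}\}.
\]
We have $\E\tr J^2=d(d+1)/p$ and $\E\tr J^3\le\E|g_{11}|^6/p^2\le15d^2/p$. By the Cauchy--Schwarz inequality,
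\[
\E\tr\{J^2(2I_d+J)^{-1}\}\ge\frac{(\E\tr J^2)^2}{2\E\tr J^2+\E\tr J^3}\ge\frac{d(d+1)}{17p}.
\]
Therefore
\begin{equation}\label{eq:valp}
\E\val_p(W)\le2n-\frac{nd}{34p}+o(\nu).
\end{equation}

Take $p=\lfloor c_2n^{2/5}d^{3/5}\rfloor$ with $c_2=1/\{34(c_3+1)\}$. Then $d\le p\le n$ for large $n$, and $nd/(34p)\ge(c_3+1)\nu$. By \eqref{eq:vallow}, \eqref{eq:valp} and concentration, $\val_p(W)<\val(W)$ with probability tending to one. On that event no solution has rank at most $p$. \qed

\end{document}
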